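\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\chit}{\chi_{\mathrm{top}}}
\newcommand{\chip}{\chi_{\mathrm{per}}}

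\begin{document}

\title{On the control of Lyapunov exponents by the cycles\\ of a polarized endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With no hyperbolicity assumption, we prove that the maximal Lyapunov exponent of an algebraic cocycle over a polarized endomorphism of a complex projective variety is the supremum of its exponents along cycles. On $\P^k$, this determines the optimal H\"older exponent of the Green function and gives a closing theorem for invariant measures.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $f$ be a holomorphic endomorphism of degree $d\geq 2$ of the complex projective space $\P^k$. Writing $\sr$ for the spectral radius, consider
\[
\chit(f):=\lim_{n\to\infty}\frac1n\log\sup_{x}\|D_xf^n\|,
\qquad
\chip(f):=\sup_{n\geq1}\ \sup_{f^n(x)=x}\frac1n\log\sr(D_xf^n).
\]
The first number is the largest Lyapunov exponent of an invariant measure of $f$. It governs the regularity of the Green function, which is H\"older continuous of every exponent $\alpha\leq 1$ such that $\alpha\chit(f)<\log d$ (see \cite{Kosek}, \cite{DS}, and \cite{DG} for more general maps). The second number depends only on the multipliers of the cycles. Clearly $\chip(f)\leq\chit(f)$, and the problem is whether equality always holds. This is a numerical form of the closing problem: to what extent are the invariant measures of $f$ approximated by cycles of $f$ itself, no perturbation being allowed?

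For products of matrices taken in a bounded set, the analogous equality is the theorem of Berger and Wang \cite{BW}. Kalinin \cite{Kalinin} established it for invertible H\"older cocycles over hyperbolic systems. Katok's closing lemma \cite{Katok} deals with measures without zero exponent. Its version for rational maps (see \cite{PU}) settles the case $k=1$, since a measure then has a single exponent.

When $k\geq 2$, Briend and Duval \cite{BD} proved that the equilibrium measure has positive exponents and is approximated by repelling cycles. Berteloot, Dupont and Molino \cite{BDM} then approximated its exponents by multipliers. However, a measure which realizes $\chit(f)$ may also have zero exponents, and the logarithm of the Jacobian need not be integrable with respect to it. Shadowing arguments do not apply to such a measure and, to our knowledge, the equality has remained open for every $k\geq2$. The closest result on non-hyperbolic measures is Dujardin's closing lemma \cite{Dujardin}. It states that, apart from explicit exceptions, the invariant measures of a polynomial automorphism of $\C^2$ are supported in the closure of the saddle cycles.

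\bigskip

We prove here that $\chit(f)=\chip(f)$ for every $f$ and every $k$. More generally, let $f$ be a polarized endomorphism of a complex projective variety $X$, possibly singular. Let $E$ be an algebraic vector bundle on $X$ and $\phi\colon E\to f^*E$ a morphism, not necessarily invertible. Denote by $\phi_n(x)\colon E_x\to E_{f^n(x)}$ its iterates. Our main result (see \ref{main}) is the formula
\[
\lim_{n\to\infty}\frac1n\log\sup_{x\in X}\|\phi_n(x)\|
=\sup_{n\geq1}\ \sup_{f^n(x)=x}\frac1n\log\sr(\phi_n(x)).
\]
On $\P^k$, it follows that $\chit(f)$ is a continuous function of $f$ (see \ref{continuity}), and that the supremum of the H\"older exponents of the Green function is $\min(1,\log d/\chip(f))$ (see \ref{holder}).

The same method gives a closing theorem for measures (see \ref{closing}). For every invariant probability measure $\nu$ on $\P^k$, there are a limit $\nu'$ of convex combinations of measures on cycles and a positive current $S$ of bidimension $(1,1)$ such that
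\[
\nu'-\nu=\ddc S,\qquad f_*S=S.
\]
Thus an ergodic measure is a limit of cycles unless its support lies in that of a non-zero invariant current of this kind. The invariant circles of a Siegel disc show that $S$ cannot be omitted. We do not attempt to classify these currents.

\bigskip

The proof does not shadow any orbit. We lift $f$ to the affine cone, and we let transfer operators with polynomial weights act on finite-dimensional spaces of differential forms with values in the cocycle. A residue computation expresses weighted sums over periodic points as sums of coefficients of these operators. No small divisor occurs in these sums, but forms of different degrees might cancel each other. The main step is to show that a simple module of forms of top degree is never cancelled (see \ref{nocancel}); one repelling cycle in general position suffices for this. The cycles then bound the operators on this module, and an interpolation formula bounds the cocycle by the operators. The resulting estimate loses a constant which does not depend on the cocycle, and tensor powers remove it.

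Several ingredients are classical. Transfer operators with algebraic weights were studied in one variable by Levin, Sodin and Yuditskii \cite{LSY}, and stable spaces of bounded degree appear in Anderson's trace formula \cite{Anderson}. The use of forms of all degrees to remove denominators from a trace formula goes back to Atiyah and Bott \cite{AB} and to Ruelle \cite{Ruelle}. The passage from traces to norms on a simple module is used in \cite{BW}, and the ideal that we attach to a linear form in \ref{upper} is that of Sch\"utzenberger's minimal realizations \cite{Schutz}. The construction of $S$ follows the duality argument of Duval and Sibony \cite{DuS}.

\medskip
\noindent{\bf Notations.}
Varieties are complex, reduced and irreducible. An endomorphism $f$ of a projective variety $X$ is \emph{polarized} if $f^*L\simeq L^{\otimes d}$ for an ample line bundle $L$ and an integer $d\geq2$. We set $\log0=-\infty$. The operator $\ddc$ is normalized so that the Fubini--Study form is $\omega=\ddc\log\|z\|$.

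\medskip
\noindent{\bf Convention.}
Open subsets of varieties are Zariski open. A property holds at a \emph{general} point if it holds on a dense open subset.

\section{Reminders and complements on invariant cones}

This section collects the facts on homogeneous maps that we need. No cocycle appears yet.

\subsection{Homogeneous lifts}

\begin{para}[Green function]\label{lift}
Let $f$ be a polarized endomorphism of $X$. By \cite[Corollary 2.2]{Fakh}, there is an embedding $X\subset\P^k$ such that $f$ extends to an endomorphism of degree $d$ of $\P^k$. We lift it to a homogeneous polynomial map $F\colon\C^{k+1}\to\C^{k+1}$ of degree $d$ with $F^{-1}(0)=\{0\}$.

The function $G:=\lim d^{-n}\log\|F^n\|$ is plurisubharmonic and satisfies $G\circ F=d\,G$. The difference $g:=G-\log\|\cdot\|$ is a continuous function on $\P^k$, the \emph{Green function} (see \cite{DS}). The sets $K:=\{G\leq0\}$ and $\Sigma:=\{G=0\}$ are compact and stable under $F$. The non-zero periodic points of $F$ lie in $\Sigma$. In particular the fixed points of $F^n$ form a bounded algebraic set, hence a finite set.
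\end{para}

\begin{para}[The constant $\kappa$]\label{kappa}
Put $H(x,y):=\int_0^1DF(y+t(x-y))\,\dd t$ and
\[
H_n(x,y):=H(F^{n-1}x,F^{n-1}y)\cdots H(Fx,Fy)H(x,y).
\]
This is a polynomial matrix of degree $d^n-1$, and
\begin{equation}\label{hefer}
F^n(x)-F^n(y)=H_n(x,y)(x-y),\qquad H_n(x,x)=D_xF^n.
\end{equation}
With $\Lambda:=\max(1,\sup_{K\times K}\|H\|)$, we have $\|H_n\|\leq\Lambda^n$ on $K\times K$. We set $\kappa:=(k+1)\log(d\Lambda)$. This constant depends only on $F$.
\end{para}

\begin{para}[Invariant cones]\label{cone}
An \emph{invariant cone} is a closed subvariety $V\subset\C^{k+1}$ of dimension $q\geq1$, stable under homotheties, such that $F(V)=V$. We fix one until the end of Section~\ref{sec3}, and we regard $F$ as an endomorphism of $V$. It is finite of degree $d^q$.

Let $R$ be the graded ring of regular functions on $V$ and $\K$ its fraction field. The degree of a non-homogeneous element of a graded module is the largest degree of its components. For $w\in R$, we put $\|w\|:=\sup_{K\cap V}|w|$.

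We choose a linear map $\pi=(\pi_1,\dots,\pi_q)\colon\C^{k+1}\to\C^q$ with $V\cap\ker\pi=\{0\}$, so that $\pi\colon V\to\C^q$ is finite. For $I\subset\{1,\dots,q\}$, we write $\dd\pi_I:=\bigwedge_{i\in I}\dd\pi_i$, and we abbreviate $\dd\pi_1\wedge\dots\wedge\dd\pi_q$ to $\dd\pi$.
\end{para}

\begin{lemm}\label{diagonal}
There are a function $h\in R\otimes_\C R$ and a matrix $B$ with entries in $R\otimes_\C R$ such that $\delta(x):=h(x,x)$ is not identically zero and
\begin{equation}\label{hB}
h(x,y)\,(x-y)=B(x,y)\,(\pi x-\pi y)\qquad(x,y\in V).
\end{equation}
We have $h(x,y)=0$ if $\pi x=\pi y$ and $x\neq y$. If $x$ is a smooth point and $v\in T_xV$, then $B(x,x)\pi v=\delta(x)v$.
\end{lemm}

\begin{proof}
The map $\pi$ is generically \'etale on $V$. Hence the components of $\pi x-\pi y$ generate the ideal of the diagonal of $V\times V$ at the generic point of the diagonal. Clearing denominators gives \eqref{hB}. The second assertion follows at once, and the third by differentiating \eqref{hB}.
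\end{proof}

\subsection{Direct images of differential forms}

\begin{para}[Traces]\label{traces}
Let $\varphi$ be a finite surjective morphism between normal varieties. The trace $\varphi_*\eta$ of a rational form $\eta$ is the rational form which, near a general point, is the sum of the pullbacks of $\eta$ by the local inverses of $\varphi$. The trace is transitive and satisfies the projection formula. If $\eta$ is regular on the smooth locus, so is $\varphi_*\eta$. Indeed, this is checked at general points of divisors, above which $\varphi$ has the local form $(z_1,z_2,\dots)\mapsto(z_1^a,z_2,\dots)$.

Let $\widetilde V$ be the normalization of $V$, and let $\Omega^i\subset\Omega^i_\K$ be the space of regular $i$-forms on the smooth locus of $\widetilde V$. It is the module of sections of a coherent reflexive sheaf, hence a finitely generated $R$-module. Homotheties grade it, and its elements of degree at most $D$ form a finite-dimensional space. Since $F(tx)=t^dF(x)$, the trace $F_*$ sends the component of degree $a$ of $\Omega^i$ to the component of degree $a/d$, which is zero if $d\nmid a$.

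For $\alpha\in\N^q$, we define a linear form $\ell_\alpha$ on $\Omega^q$ by
\[
\pi_*\eta=\sum_\alpha\ell_\alpha(\eta)\,z^\alpha\,\dd z,\qquad \dd z:=\dd z_1\wedge\dots\wedge\dd z_q.
\]
It vanishes on forms of degree at most $|\alpha|$. Finally, we write $h(x,y)=\sum_lh'_l(x)h''_l(y)$. For $\gamma\in\K$, the value of $\pi^*\pi_*(\gamma\,\dd\pi)$ at a general point $x$ is $\sum_{\pi y=\pi x}\gamma(y)\,\dd\pi$. Lemma \ref{diagonal} therefore gives
\begin{equation}\label{reproduce}
\sum_{l,\alpha}\ell_\alpha(h''_l\eta)\,h'_l\,\pi^\alpha\,\dd\pi=\sum_lh'_l\,\pi^*\pi_*(h''_l\eta)=\delta\,\eta\qquad(\eta\in\Omega^q).
\end{equation}
\end{para}

\begin{lemm}[Sums over coincidence points]\label{expansion}
Let $n\geq1$. There is a family $\Xi_n$ of $d^{qn}\deg(\pi|_V)$ points of $V$, repetitions being allowed, all satisfying $\pi F^n(x)=\pi(x)$, such that for every $\gamma\in R$,
\begin{equation}\label{eq-expansion}
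\sum_{x\in\Xi_n}\gamma(x)=\sum_{I\subset\{1,\dots,q\}}\varepsilon_I\sum_{\alpha\in\N^q}\ell_\alpha\bigl(\dd\pi_I\wedge F^n_*(\gamma\,\pi^\alpha\,\dd\pi_{I^c})\bigr).
\end{equation}
The signs $\varepsilon_I=\pm1$ depend only on $I$, and only finitely many terms are non-zero.
\end{lemm}

\begin{proof}
1) Put $\Psi_t:=\pi F^n-t\pi$. The morphism $(x,t)\mapsto(\Psi_t(x),t)$ from $\widetilde V\times\C$ to $\C^q\times\C$ is weighted homogeneous if $t$ has weight $d^n-1$, and the preimage of the origin is a point. Hence it is finite. For $\eta\in\Omega^q$, the trace of $\eta\wedge\dd t$ is thus $\tau_\eta(z,t)\,\dd z\wedge\dd t$ for a polynomial $\tau_\eta$.

For each fixed $t$, this morphism is \'etale above $(z,t)$ when $z$ is general. It follows that $(\Psi_t)_*\eta=\tau_\eta(\cdot,t)\,\dd z$ and that $\deg\Psi_t=\deg\Psi_0=d^{qn}\deg(\pi|_V)$.

2) Near a general point $(z,t)$, the function $\tau_\eta$ is a sum of Cauchy integrals
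\[
\frac1{(2\pi i)^q}\int\frac{\eta}{\prod_j(\pi_jF^n-t\pi_j-z_j)}
\]
over fixed tori, one around each preimage. Differentiation under the integral gives $\partial_t\tau_\eta=\sum_j\partial_{z_j}\tau_{\pi_j\eta}$. This identity between polynomials holds everywhere. By Taylor's formula in $t$,
\[
\tau_\eta(0,1)=\sum_\alpha\frac1{\alpha!}\,\partial_z^\alpha\tau_{\pi^\alpha\eta}(0,0)=\sum_\alpha\ell_\alpha\bigl(F^n_*(\pi^\alpha\eta)\bigr).
\]
The terms with $|\alpha|$ large vanish for degree reasons.

3) Take $\eta=\gamma\,\Psi_1^*\dd z$. We have $\Psi_1^*\dd z=\sum_I\varepsilon_I\,F^{n*}\dd\pi_I\wedge\dd\pi_{I^c}$, so the projection formula identifies $\tau_\eta(0,1)$ with the right side of \eqref{eq-expansion}. On the other hand, $\tau_\eta(z,1)=\sum_{\Psi_1(x)=z}\gamma(x)$ for general $z$. As $\Psi_1$ is proper, there is a sequence of such points $z$ tending to $0$ along which the fibres converge. Their limit is the required family $\Xi_n$.
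\end{proof}

\subsection{Repelling cycles in general position}

\begin{para}[Reminder]\label{DNT}
Consider a dominant meromorphic self-map of a compact K\"ahler manifold whose topological degree $d_t$ exceeds its other dynamical degrees. Let $P_n$ be the set of repelling periodic points of period dividing $n$. By \cite[Theorem 1.1]{DNT} (see also \cite{BD}, \cite{Guedj}), the measures $d_t^{-n}\sum_{x\in P_n}\delta_x$ converge to a probability measure which gives no mass to proper analytic subsets. For repelling points of singular polarized varieties, compare \cite[Proposition 4.8]{JSX}. We need the following variant, which concerns whole cycles.
\end{para}

\begin{lemm}\label{repelling}
Let $U$ be a dense open subset of the smooth locus of $V$. Then $U$ contains a cycle $x,Fx,\dots,F^nx=x$ such that all eigenvalues of $D_xF^n$ on $T_xV$ have modulus greater than $1$.
\end{lemm}

\begin{proof}
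The map $F$ extends to a polarized endomorphism of the closure of $V$ in $\P^{k+1}$. Choose a projective resolution of this closure which is an isomorphism above $U$. The induced rational map has dynamical degrees $1,d,\dots,d^q$, since these degrees can be computed with a big and nef class \cite{Dang}. By \ref{DNT}, the set $U$ contains at least $(1-o(1))d^{qn}$ repelling fixed points of $F^n$.

The fixed points of $F^n$ are finite in number and are defined by equations of degree $d^n$. By B\'ezout's inequality, $O(d^{(q-1)n})$ of them lie in $V\setminus U$. Hence only $O(nd^{(q-1)n})$ of them have an orbit which leaves $U$.
\end{proof}

\section{On the transfer operators of a cocycle}

The aim of this section is Proposition \ref{nocancel}.

\subsection{Cocycles on an invariant cone}

\begin{defi}\label{def-cocycle}
A \emph{cocycle} on $V$ is a pair $(A,\cN)$, where $A$ is an $r\times r$ matrix over $R$ and $\cN$ is a $\K$-subspace of $\K^r$ such that $A\cN\subset\K\cdot F^*\cN$. We put $A_n(x):=A(F^{n-1}x)\cdots A(x)$.

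On a dense open set $U$, the space $\cN$ defines a subbundle of the trivial bundle, with fibres $\cN_x\subset\C^r$. By continuity, $A_n(x)\cN_x\subset\cN_{F^nx}$ as soon as $x$ and $F^nx$ belong to $U$.
\begin{itemize}
\item Let $\rho>0$. The cocycle is \emph{$\rho$-bounded on cycles} if $U$ can be chosen so that $\sr(A_n(x)|_{\cN_x})\leq\rho^n$ whenever $x\in U$, $n\geq1$ and $F^nx=x$.
\item A \emph{subcocycle} is a cocycle $(A,\cN')$ with $\cN'\subset\cN$. The cocycle is \emph{simple} if $\cN\neq0$ and its only subcocycles are $0$ and itself.
\end{itemize}
\end{defi}

\begin{rema}\label{rema-simple}
The kernel of $A$ in $\cN$ is a subcocycle. For a simple cocycle, $A$ is therefore zero or injective on $\cN$.
\end{rema}

\begin{lemm}[Quotients]\label{quotient}
Let $(A,\cN')$ be a proper subcocycle of $(A,\cN)$. There are a cocycle $(A'',\cN'')$ and a matrix $C$ over $R$ which induces an isomorphism $\cN/\cN'\simeq\cN''$ and satisfies $(F^*C)A=A''C$. If $(A,\cN)$ is $\rho$-bounded on cycles, so are $(A,\cN')$ and $(A'',\cN'')$.
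\end{lemm}

\begin{proof}
Take for the rows of $C$ a finite set of generators of the $R$-module of row vectors which vanish on $\cN'$. The kernel of $C$ in $\K^r$ is $\cN'$. The rows of $(F^*C)A$ vanish on $\cN'$, so $(F^*C)A=A''C$ for a matrix $A''$ over $R$. Put $\cN'':=C\cN$. For the last assertion, shrink $U$ so that $0\to\cN'\to\cN\to\cN''\to0$ is an exact sequence of bundles on $U$, and use the relation $C(F^nx)A_n(x)=A''_n(x)C(x)$.
\end{proof}

\subsection{Transfer operators: case of a simple cocycle}

\begin{para}[Notations]\label{nota-simple}
From here to the end of \ref{sec-growth}, $(A,\cN)$ is a simple cocycle, $\rho$-bounded on cycles, and $A$ is injective on $\cN$.

Choose a projector $P_0$ of $\K^r$ onto $\cN$. Shrinking the set $U$ of \ref{def-cocycle}, we may assume that $P_0$ is regular on $U$ and that $U=\{c_1\neq0\}$ with $c_1\in R$. After replacing $c_1$ by a power, the matrix $P:=c_1P_0$ has entries in $R$ and vanishes outside $U$. We denote its columns by $P_j$, and we put $c:=c_1\delta$. We fix an integer $m$ such that
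\[
m>d^q+\deg c,\qquad m\geq q+q\deg B+\deg h,
\]
and we put $b:=m+\deg A$.
\end{para}

\begin{para}[The transfer algebra]\label{algebra}
Let $\cT_n$ be the space of pairs $(w,n)$ with $w\in R$ of degree at most $m(d^n-1)$. The rule
\[
(w,n)\cdot(w',n'):=(w'\cdot F^{n'*}w,\ n+n')
\]
makes $\cT:=\bigoplus_{n\geq0}\cT_n$ a unital $\C$-algebra, in which $\cT_+:=\bigoplus_{n\geq1}\cT_n$ is a two-sided ideal. By the projection formula, $\cT$ acts on
\[
M^i:=(\Omega^i)^r\cap(\cN\otimes_\K\Omega^i_\K)
\qquad\text{through}\qquad
\cL_{w,n}(\eta):=F^n_*(w\,A_n\,\eta).
\]
Let $M^i_D$ be the finite-dimensional subspace of elements of degree at most $D$. Since $\deg(wA_n)\leq b(d^n-1)$, we have
\begin{equation}\label{contract}
\cT_+\,M^i_D\subset M^i_{b+D/2}\qquad(D\geq0).
\end{equation}
In particular $M^i_D$ is a $\cT$-submodule when $D\geq2b$.
\end{para}

\begin{lemm}\label{separate}
Let $n\geq1$.
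\begin{enumerate}
\item For a general point $y\in V$, there is $u\in R$ of degree at most $d^q(d^n-1)$ which equals $1$ at $y$ and vanishes at the other points of $F^{-n}(F^ny)$.
\item Let $\sigma\in\cN\otimes_\K\Omega^i_\K$. If $F^n_*(uA_n\sigma)=0$ for every $u\in R$ of degree at most $d^q(d^n-1)$, then $\sigma=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $0\leq j<n$, choose $u_j$ of degree less than $d^q$ which equals $1$ at $F^jy$ and vanishes at the other points of its fibre under $F$. Then $u:=\prod_jF^{j*}u_j$ satisfies the first assertion. In the second one, evaluation at $F^ny$ gives $A_n\sigma=0$, and $A_n$ is injective on $\cN$.
\end{proof}

\begin{para}[Values of a submodule]\label{values}
At a point $y\in U$ where $F$ is an \'etale map between smooth points, and such that $Fy\in U$, consider
\[
L^i_y:=A(y)\otimes\textstyle\bigwedge^i(D_yF^*)^{-1}\colon\ \cN_y\otimes\bigwedge^iT^*_yV\longrightarrow\cN_{Fy}\otimes\bigwedge^iT^*_{Fy}V.
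\]
If $y$ is general and $u$ is given by \ref{separate} with $n=1$, then $(\cL_{u,1}\eta)(Fy)=L^i_y\,\eta(y)$ for all $i$ and all $\eta\in M^i$. Let $\Gamma$ be a finite-dimensional submodule of a direct sum of modules $M^i$. It follows that, on a dense open set, the spaces of values $\Gamma(y)$ form a subbundle which is stable under the corresponding direct sum of the maps $L^i_y$.

In particular, the values of a non-zero finite-dimensional submodule $Q\subset M^q$ define a non-zero subcocycle of $\cN$, because $\bigwedge^qT^*_yV$ is a line. By simplicity,
\begin{equation}\label{Qspans}
Q(y)=\cN_y\otimes\textstyle\bigwedge^qT^*_yV\qquad\text{for general }y.
\end{equation}
\end{para}

\begin{prop}[Absence of cancellation]\label{nocancel}
Let $Q$ be a simple finite-dimensional submodule of $M^q$, and let $i<q$. Then $Q$ is not a composition factor of any finite-dimensional submodule of $M^i$.
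\end{prop}

\begin{proof}
Otherwise, a finite-dimensional submodule of $M^i$ maps onto $Q$. Let $\Gamma\subset M^i\oplus M^q$ be the graph of this map.

1) We claim that, for general $y$, the first projection is injective on $\Gamma(y)$. It suffices to prove the following: if $\gamma_j\in\Gamma$ and $r_j\in R$ satisfy $\sum_jr_j\gamma_j=(0,\sigma)$, then $\sigma=0$. Since $m>d^q$, for $n$ large we have $(ur_j,n)\in\cT_n$ for all $j$ and all $u$ of degree at most $d^q(d^n-1)$. Then
\[
\sum_j\cL_{ur_j,n}\gamma_j=\bigl(0,F^n_*(uA_n\sigma)\bigr)
\]
belongs to the graph $\Gamma$, so it is zero. Lemma \ref{separate} gives $\sigma=0$.

2) By \eqref{Qspans}, the second projection of $\Gamma(y)$ is surjective for general $y$. Choose a dense open set on which these two properties and those of \ref{values} hold, and on which $A(y)$ is injective on $\cN_y$. By \ref{repelling}, it contains a repelling cycle $x,\dots,F^nx=x$.

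Let $\mu_1,\dots,\mu_q$ be the eigenvalues of $D_xF^n$ on $T_xV$. The eigenvalues $\beta$ of $A_n(x)|_{\cN_x}$ are non-zero. The composite of the maps $L^i_y$ along the cycle has eigenvalues $\beta/\prod_{j\in J}\mu_j$, with $|J|=i$. That of the maps $L^q_y$ has eigenvalues $\beta/(\mu_1\cdots\mu_q)$.

The space $\Gamma(x)$ is stable under the direct sum of these two composites. It injects into the first summand and maps onto the second. Hence each eigenvalue of the second composite is an eigenvalue of the first. But $|\mu_j|>1$ for all $j$, and $i<q$. The eigenvalue of least modulus of the second composite is therefore smaller in modulus than every eigenvalue of the first, a contradiction.
\end{proof}

\section{Control of the exponents on an invariant cone}\label{sec3}

We first treat a simple cocycle, with a loss equal to $\kappa$. The general case follows by d\'evissage, and tensor powers then remove the loss.

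\subsection{From cycles to transfer operators}

\begin{para}[A linear form supported on cycles]\label{defZ}
With the family $\Xi_n$ of \ref{expansion}, we define a linear form $Z$ on $\cT_+$ by
\[
Z(w,n):=\sum_{x\in\Xi_n}w(x)\,h(x,F^nx)\,\tr\bigl(A_n(x)P(x)\bigr).
\]
By \ref{diagonal} and \ref{nota-simple}, a point $x$ contributes only if $F^nx=x$ and $x\in U$. In that case $x\in K$, and $\tr(A_n(x)P(x))=c_1(x)\tr(A_n(x)|_{\cN_x})$. Since the cocycle is $\rho$-bounded on cycles, there is a constant $C_1$, independent of $w$ and $n$, such that
\begin{equation}\label{boundZ}
|Z(w,n)|\leq C_1(d^q\rho)^n\|w\|.
\end{equation}
\end{para}

\begin{lemm}\label{decomposeZ}
There are integers $D'\geq D\geq2b$, with $M^q_D\neq0$, and linear forms $Z_0,\dots,Z_q$ on $\cT_+$ with sum $Z$, having the following properties.
\begin{enumerate}
\item The form $Z_i$ vanishes on the elements of $\cT_+$ which annihilate $M^i_{D'}$.
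\item For $z\in\cT_+$, the map $\eta\mapsto z\cdot(c\eta)$ preserves $M^q_D$, and its trace on this space is $\varepsilon_\emptyset Z_q(z)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For a tuple $\iota=(I,\alpha,l,j)$, put $i=q-|I|$ and define
\[
\eta_\iota:=h'_l\,\pi^\alpha P_j\,\dd\pi_{I^c}\in M^i,
\qquad
\lambda_\iota(\eta):=\ell_\alpha\bigl(h''_l\,\dd\pi_I\wedge\eta^{(j)}\bigr)\quad(\eta\in M^i),
\]
where $\eta^{(j)}$ is the $j$-th coordinate of $\eta$. Apply \ref{expansion} to
\[
\gamma=w\sum_{l,j}h'_l\,(F^{n*}h''_l)\,(A_nP_j)^{(j)}.
\]
By the projection formula, $Z=\sum_iZ_i$ with
\[
Z_i(z):=\sum_{|I|=q-i}\varepsilon_I\sum_{\alpha,l,j}\lambda_\iota(z\cdot\eta_\iota).
\]

Choose an integer $a\geq0$ such that, for every $\iota$, we have $\deg\eta_\iota\leq|\alpha|+a$ and $\lambda_\iota$ vanishes in degree at most $|\alpha|-a$. Choose $D\geq2b+2a$ with $M^q_D\neq0$, and put $D':=D+2a$. Let $z\in\cT_+$. By \eqref{contract}, there are two cases.
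\begin{itemize}
\item If $|\alpha|\geq D+a$, then $\deg(z\cdot\eta_\iota)\leq b+(|\alpha|+a)/2\leq|\alpha|-a$. Thus $\lambda_\iota(z\cdot\eta_\iota)=0$. Moreover $\lambda_\iota$ vanishes on $M^i_D$.
\item If $|\alpha|<D+a$, then $\eta_\iota\in M^i_{D'}$ and $z\cdot\eta_\iota\in M^i_D$.
\end{itemize}
This proves the first property.

Let $\eta\in M^q_D$. Formula \eqref{reproduce} and the equality $P\eta=c_1\eta$ give $c\eta=\sum\lambda_\iota(\eta)\,\eta_\iota$, where the sum is over the tuples with $I=\emptyset$ and $|\alpha|<D+a$. Hence $z\cdot(c\eta)=\sum\lambda_\iota(\eta)\,z\cdot\eta_\iota$. This defines an endomorphism of $M^q_D$ with trace $\sum\lambda_\iota(z\cdot\eta_\iota)=\varepsilon_\emptyset Z_q(z)$.
\end{proof}

We now fix a simple submodule $Q$ of $M^q_D$, and a norm on $Q$.

\begin{prop}\label{upper}
There is a constant $C_2$ such that, for all $n\geq1$ and all $(w,n)\in\cT_n$,
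\[
\bigl\|\cL_{w,n}|_Q\bigr\|\leq C_2(d^q\rho)^n\|w\|.
\]
\end{prop}

\begin{proof}
Consider the two-sided ideal
\[
\mathfrak k:=\{z\in\cT\ :\ Z(z'zz'')=0\text{ for all }z',z''\in\cT_+\}.
\]
By \ref{decomposeZ}, it contains the annihilator of $\bigoplus_iM^i_{D'}$, so it has finite codimension.

$\bullet$ Step 1: {\it the ideal $\mathfrak k$ annihilates $Q$.}

By Burnside's theorem, $\cT$ maps onto the simple algebra $\operatorname{End}_\C(Q)$. Every two-sided ideal of $\cT$ therefore either annihilates $Q$ or maps onto $\operatorname{End}_\C(Q)$.

The ideal $\cT_+$ does not annihilate $Q$, by \ref{separate}. Neither does the annihilator $\mathfrak b$ of $M':=\bigoplus_{i<q}M^i_{D'}$. Indeed, $\cT/\mathfrak b$ embeds in a finite direct sum of copies of $M'$. Its simple modules are thus composition factors of $M'$, and $Q$ is not one of them by \ref{nocancel}.

Suppose that $\mathfrak k$ does not annihilate $Q$. Then $\mathfrak a:=\cT_+\,\mathfrak k\,\mathfrak b\,\cT_+$ maps onto $\operatorname{End}_\C(Q)$. The forms $Z$ and $Z_0,\dots,Z_{q-1}$ vanish on $\mathfrak a$, hence so does $Z_q$.

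Let $u\in R$ have degree at most $d^q(d-1)$. By the choice of $m$, the element $y:=(uc,1)$ belongs to $\cT_1$. For $z\in\mathfrak a$, Lemma \ref{decomposeZ} gives
\[
\tr(zy\mid M^q_D)=\varepsilon_\emptyset Z_q\bigl(z\cdot(u,1)\bigr)=0.
\]
Every positive power of $zy$ belongs to $\mathfrak ay$, and so has trace zero. Thus $zy$ is nilpotent on $M^q_D$, and in particular $\tr(zy\mid Q)=0$. As $z|_Q$ is an arbitrary endomorphism, $y$ annihilates $Q$. We obtain $F_*(uA\,c\eta)=0$ for all such $u$ and all $\eta\in Q$. By \ref{separate}, this forces $Q=0$, which is absurd.

$\bullet$ Step 2: {\it conclusion.}

The dual of $\cT/\mathfrak k$ is spanned by finitely many linear forms $z\mapsto Z(z'zz'')$ with $z',z''$ homogeneous. By Step 1, the coefficients of the action on $Q$ are linear combinations of these forms. If $z'=(w',n')$ and $z''=(w'',n'')$, the stability of $K\cap V$ under $F$ and \eqref{boundZ} give
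\[
|Z(z'\cdot(w,n)\cdot z'')|\leq C_1(d^q\rho)^{n'+n+n''}\|w'\|\,\|w\|\,\|w''\|.
\]
The proposition follows.
\end{proof}

\subsection{From transfer operators to the cocycle}\label{sec-growth}

In the next estimate, the orbit may meet the critical locus or the singular locus at intermediate times.

\begin{prop}\label{growth}
There are a dense open set $U_0\subset U$ and a continuous function $\theta\colon U_0\to\R_{>0}$ such that
\[
\bigl\|A_n(x)|_{\cN_x}\bigr\|\leq\theta(x)\,\theta(F^nx)\,\rho^n\exp(n\kappa)
\]
whenever $n\geq1$, $x\in K\cap U_0$ and $F^nx\in U_0$.
\end{prop}

\begin{proof}
Let $(v_j\,\dd\pi)_j$ be a basis of $Q$, with $v_j\in\cN$. By \eqref{Qspans}, there is a dense open set $U_0\subset U$ on which $\delta$ does not vanish and the $v_j$ are regular and span the fibres of $\cN$.

1) Fix $n\geq1$. For $x,y\in V$, define a $q\times q$ matrix and a scalar by
\[
W_x(y):=\pi\,H_n(x,y)\,B(x,y),\qquad w_x(y):=h(x,y)\det W_x(y).
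\]
The degree of $w_x$ is at most $\deg h+q(d^n-1+\deg B)\leq m(d^n-1)$, so $(w_x,n)\in\cT_n$. For $x\in K\cap V$, we have $\|w_x\|\leq C_3\Lambda^{qn}$, with $C_3$ independent of $x$ and $n$.

2) By \eqref{hefer} and \eqref{hB},
\[
W_x(y)(\pi x-\pi y)=h(x,y)\,\pi(F^nx-F^ny).
\]
Suppose that $F^ny=F^nx$ and $y\neq x$. If $\pi y\neq\pi x$, then $\det W_x(y)=0$. Otherwise $h(x,y)=0$. In both cases $w_x(y)=0$.

Define $J_n\in\K$ by $F^{n*}\dd\pi=J_n\,\dd\pi$. For general $x$, Lemma \ref{diagonal} shows that $W_x(x)\circ\pi=\delta(x)\,\pi\circ D_xF^n$ on $T_xV$. Hence $w_x(x)=\delta(x)^{q+1}J_n(x)$.

3) Write $\cL_{w_x,n}(v_j\,\dd\pi)=\sum_{j'}p_{jj'}(x)\,v_{j'}\,\dd\pi$. The functions $p_{jj'}$ belong to $R$, since $w_x$ depends polynomially on $x$. At a general point $z$, the left side equals
\[
\sum_{F^ny=z}\frac{w_x(y)A_n(y)v_j(y)}{J_n(y)}\ \dd\pi.
\]
Take $x$ general and $z=F^nx$. By 2), only $y=x$ contributes, and the Jacobian cancels:
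\begin{equation}\label{interpolation}
\delta(x)^{q+1}A_n(x)v_j(x)=\sum_{j'}p_{jj'}(x)\,v_{j'}(F^nx).
\end{equation}
By continuity, \eqref{interpolation} holds whenever $x$ and $F^nx$ belong to $U_0$. If moreover $x\in K$, then \ref{upper} and 1) give
\[
|p_{jj'}(x)|\leq C_4(d^q\Lambda^q\rho)^n\leq C_4\rho^n\exp(n\kappa),
\]
with $C_4$ independent of $x$ and $n$. As the $v_j(x)$ span $\cN_x$ and $\delta(x)\neq0$, the proposition follows.
\end{proof}

\subsection{General case}

\begin{para}[Exponents]\label{exponents}
Let $\widehat\nu$ be an $F$-invariant probability measure on $K\cap V$ which gives no mass to proper subvarieties of $V$. Almost every orbit then stays in any given dense open set. Let $(A,\cN)$ be any cocycle, and endow $\C^r$ with its Hermitian norm. Since $A$ is bounded on $K\cap V$, Kingman's subadditive ergodic theorem shows that
\[
\chi(x):=\lim_{n\to\infty}\frac1n\log\bigl\|A_n(x)|_{\cN_x}\bigr\|\in\R\cup\{-\infty\}
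\]
exists almost everywhere.
\end{para}

\begin{theo}\label{cone-theorem}
With the notations of \ref{exponents}, if $(A,\cN)$ is $\rho$-bounded on cycles, then $\chi\leq\log\rho$ almost everywhere.
\end{theo}

\begin{proof}
Put $\lambda:=\log\rho+\kappa$. We first prove that $\chi\leq\lambda$ almost everywhere, by induction on $\dim\cN$.

1) Suppose that the cocycle is simple. If $A$ vanishes on $\cN$, there is nothing to prove. Otherwise \ref{growth} applies, by \ref{rema-simple}. By Poincar\'e recurrence, for almost every $x$ the sequence $\theta(F^nx)$ has a bounded subsequence. Hence $\chi(x)\leq\lambda$.

2) Suppose that there is a non-zero proper subcocycle $\cN'$. In the orthogonal decompositions $\cN_x=\cN'_x\oplus\cN_x'^{\perp}$, the map $A_n(x)$ is block triangular. Let $a'_n(x)$ and $a''_n(x)$ be its diagonal blocks. Their exponents exist by Kingman's theorem.

By \ref{quotient} and the induction hypothesis, the exponents of $(A,\cN')$ and $(A'',\cN'')$ are at most $\lambda$. The isomorphisms $\cN_x'^{\perp}\simeq\cN''_x$ conjugate $a''_n$ to the latter cocycle. Poincar\'e recurrence then shows that the exponent of $a''_n$ is also at most $\lambda$. Put
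\[
\psi_n:=\log\max\bigl(\|a'_n\|,\|a''_n\|,\exp(n\lambda)\bigr).
\]
The functions $\psi_n/n$ are uniformly bounded and tend to $\lambda$ almost everywhere.

Fix $n$. The off-diagonal block of $A_n(x)$ is bounded uniformly in $x$. Multiplying the norm on $\cN'$ by a small constant, which changes neither $\chi$ nor $\psi_n$, we may assume that this block has norm at most $\exp(n\lambda)$. Then $\log\|A_n(x)|_{\cN_x}\|\leq\psi_n(x)+\log2$. Birkhoff's theorem for $F^n$ gives
\[
\int\max(\chi,\lambda)\,\dd\widehat\nu\leq\frac1n\int(\psi_n+\log2)\,\dd\widehat\nu.
\]
The right side tends to $\lambda$. Hence $\chi\leq\lambda$ almost everywhere.

3) For $N\geq1$, the cocycle $(A^{\otimes N},\cN^{\otimes N})$ is $\rho^N$-bounded on cycles and has exponent $N\chi$. Since $\kappa$ depends only on $F$, what precedes gives $N\chi\leq N\log\rho+\kappa$ almost everywhere. It remains to let $N$ tend to infinity.
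\end{proof}

\section{Polarized endomorphisms and closing of invariant measures}

We now return to the projective setting of \ref{lift}.

\subsection{The maximal exponent}

\begin{lemm}[Lifting of measures]\label{lift-measure}
Let $\nu$ be an ergodic $f$-invariant probability measure on $X$. There are an integer $p\geq1$, a subvariety $Y\subset X$ with $f^p(Y)=Y$ and $\nu(Y)>0$, and a probability measure $\widehat\nu$ with the following properties. If $V$ is the cone over $Y$, then $\widehat\nu$ is carried by $\Sigma\cap V$, is $F^p$-invariant, projects to $\nu|_Y/\nu(Y)$, and gives no mass to proper subvarieties of $V$.
\end{lemm}

\begin{proof}
Choose a subvariety $Y$ of least dimension with $\nu(Y)>0$. The varieties $f^j(Y)$ have the same dimension and have mass at least $\nu(Y)$. Two distinct ones meet in a null set, so there are only finitely many of them. Replacing $Y$ by one of them, we may assume that $f^p(Y)=Y$. The sets $Y\subset f^{-p}(Y)$ have the same mass, hence $\nu|_Y$ is $f^p$-invariant.

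Define $\widehat\nu$ by putting the Haar measure on each fibre of the circle bundle $\Sigma\cap V\to Y$. It is invariant, because $t\mapsto t^{d^p}$ preserves the Haar measure of the circle. A non-zero regular function on $V$ has finitely many zeros on the line above $y$, for every $y$ outside a proper closed subset of $Y$. Its zero set is therefore $\widehat\nu$-null.
\end{proof}

\begin{theo}\label{main}
Let $f$ be a polarized endomorphism of a complex projective variety $X$. Let $E$ be an algebraic vector bundle on $X$, endowed with a continuous norm, and let $\phi\colon E\to f^*E$ be a morphism. Put $\phi_n(x):=\phi(f^{n-1}x)\circ\dots\circ\phi(x)$. Then
\[
\lim_{n\to\infty}\frac1n\log\sup_{x\in X}\|\phi_n(x)\|
=\sup_{n\geq1}\ \sup_{f^n(x)=x}\frac1n\log\sr(\phi_n(x)).
\]
In particular, $\chit(f)=\chip(f)$ for every endomorphism $f$ of degree at least $2$ of $\P^k$.
\end{theo}

\begin{proof}
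0) The inequality $\geq$ is clear. For the converse, we use the semi-uniform subadditive ergodic theorem \cite[Theorem A.3]{Morris}: for a continuous self-map of a compact metric space and a subadditive sequence of upper semicontinuous functions $\psi_n$ with values in $\R\cup\{-\infty\}$, the limit of $\frac1n\sup\psi_n$ is the supremum, over ergodic measures $\nu$, of $\lim\frac1n\int\psi_n\,\dd\nu$. So let $\rho>0$ be such that $\log\rho$ bounds the right side, and let $\nu$ be ergodic. We must show that the $\nu$-almost sure limit of $\frac1n\log\|\phi_n(x)\|$ is at most $\log\rho$.

1) Choose $a_0\geq0$ such that $E^\vee(a_0)$ is globally generated. The graded module $\bigoplus_{a\geq a_0}H^0(X,E^\vee(a))$ over $\C[z_0,\dots,z_k]$ has finitely many homogeneous generators $\xi_1,\dots,\xi_r$. We view an element of degree $a$ as a family of linear forms $\xi(\widehat x)$ on $E_x$, homogeneous of degree $a$ in a non-zero lift $\widehat x$ of $x$. The family $\widehat x\mapsto\xi(F\widehat x)\circ\phi(x)$ is then an element of degree $da$ of the same module. Hence there is a polynomial matrix $A$ such that the injections
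\[
\iota(\widehat x):=(\xi_1(\widehat x),\dots,\xi_r(\widehat x))\colon E_x\to\C^r
\qquad\text{satisfy}\qquad
\iota(F\widehat x)\circ\phi(x)=A(\widehat x)\circ\iota(\widehat x).
\]

2) Let $p$, $Y$, $V$ and $\widehat\nu$ be given by \ref{lift-measure}. The images of the maps $\iota(\widehat x)$ form a subbundle $\cN$ on $V\setminus\{0\}$, and $(A_p,\cN)$ is a cocycle for $F^p$ on $V$. It is $\rho^p$-bounded on cycles, since non-zero periodic points of $F$ project to periodic points of $f$. By \ref{cone-theorem}, applied to $F^p$, its exponent is at most $p\log\rho$ almost everywhere. On the compact set $\Sigma\cap V$, the maps $\iota(\widehat x)$ distort norms by a bounded factor. The required inequality thus holds at $\nu$-almost every point of $Y$, and this suffices since $\nu(Y)>0$.
\end{proof}

For a non-zero homogeneous polynomial $s$, we denote by $\varphi_s$ the upper semicontinuous function $\log|s|-(\deg s)G$ on $\P^k$. A \emph{periodic measure} is the invariant probability measure on a cycle.

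\begin{prop}\label{scalar}
Let $f$ be an endomorphism of degree at least $2$ of $\P^k$. For every invariant probability measure $\nu$ and every $s$ as above,
\[
\int\varphi_s\,\dd\nu\leq\sup_{\mu\ \mathrm{periodic}}\int\varphi_s\,\dd\mu.
\]
\end{prop}

\begin{proof}
By ergodic decomposition, we may assume that $\nu$ is ergodic. Let $\log\rho$ be a real upper bound for the right side, and take $p$, $V$, $\widehat\nu$ as in \ref{lift-measure}. On $\Sigma$, we have $\varphi_s=\log|s|$. The rank one cocycle $(\prod_{j<p}F^{j*}s,\K)$ for $F^p$ is therefore $\rho^p$-bounded on cycles. By Birkhoff's theorem, its exponent is $p\int\varphi_s\,\dd\nu$ almost everywhere. We conclude by \ref{cone-theorem}.
\end{proof}

\subsection{Continuity and regularity of the Green function}

From now on, $f$ is an endomorphism of degree $d\geq2$ of $\P^k$.

\begin{coro}\label{continuity}
For $1\leq j\leq k$, the number $\lim\frac1n\log\sup_x\|\bigwedge^jD_xf^n\|$ depends continuously on $f$. In particular $\chit(f)$ does.
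\end{coro}

\begin{proof}
By subadditivity, this limit is an infimum of continuous functions of $f$, so it is upper semicontinuous. A fixed point of $f^n$ is isolated, hence has positive index. It is thus approximated by fixed points of the $n$-th iterates of nearby maps, with nearby differentials. Theorem \ref{main}, applied to $\bigwedge^jDf$, now gives lower semicontinuity.
\end{proof}

The two estimates in the next proof are classical in nature (compare \cite{Kosek}, \cite{DS}, \cite{DG}). Theorem \ref{main} shows that they match.

\begin{coro}\label{holder}
The supremum of the $\alpha\in(0,1]$ for which the Green function $g$ is $\alpha$-H\"older equals $\min(1,\log d/\chip(f))$.
\end{coro}

\begin{proof}
1) We have $g=\sum_{n\geq0}d^{-n}g_1\circ f^n$, where $g_1:=d^{-1}\log\|F\|-\log\|\cdot\|$ is smooth. The $\alpha$-H\"older seminorm of $g_1\circ f^n$ is $O(\sup_x\|D_xf^n\|^\alpha)$. Hence $g$ is $\alpha$-H\"older if $\alpha\chit(f)<\log d$. By \ref{main}, this condition reads $\alpha\chip(f)<\log d$.

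2) Conversely, suppose that $g$ is $\alpha$-H\"older. Let $x$ be a fixed point of $f^n$, and let $\lambda$ be an eigenvalue of $D_xf^n$ of maximal modulus. We must show that $|\lambda|^\alpha\leq d^n$, and we may assume that $|\lambda|>1$.

Let $v$ be an eigenvector for $\lambda$. In a chart centred at $x$ and for a suitable norm, $f^n$ has Lipschitz constant less than $|\lambda|^2$ near $x$. The maps $t\mapsto f^{nj}(\lambda^{-j}tv)$ therefore converge near $t=0$. Their limit $\gamma$ satisfies $\gamma'(0)=v$ and $f^n(\gamma(t))=\gamma(\lambda t)$, and this equation extends $\gamma$ to $\C$.

Lift $\gamma$ to a holomorphic map $\widehat\gamma\colon\C\to\C^{k+1}\setminus\{0\}$. The function $u:=G\circ\widehat\gamma$ is subharmonic, and $u(\lambda t)-d^nu(t)$ is harmonic. The mass $m(r)$ of $\ddc u$ on the disc of radius $r$ thus satisfies $m(|\lambda|r)=d^nm(r)$. If $m$ were zero, $u$ would be the real part of an entire function $\psi$. Then $\exp(-\psi)\widehat\gamma$ would take its values in $\Sigma$ and be constant, whereas $\gamma$ is not constant. Hence $m(|\lambda|^{-j})=d^{-nj}m(1)>0$. As $u$ is $\alpha$-H\"older near $0$, Jensen's formula gives $m(r)=O(r^\alpha)$. It follows that $|\lambda|^\alpha\leq d^n$.
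\end{proof}

\subsection{Closing of invariant measures}

We denote by $\cC$ the closed convex hull of the periodic measures, for the weak topology. It is a compact set of invariant probability measures.

\begin{lemm}\label{dominate}
For every invariant probability measure $\nu$, there is $\nu'\in\cC$ such that
\[
\int(\psi-g)\,\dd\nu\leq\int(\psi-g)\,\dd\nu'
\]
for every smooth real function $\psi$ with $\omega+\ddc\psi>0$.
\end{lemm}

\begin{proof}
1) We first find $\nu'\in\cC$ such that $\int\varphi_s\,\dd\nu\leq\int\varphi_s\,\dd\nu'$ for all $s$. Each of these conditions is closed in $\nu'$, and is empty if $\int\varphi_s\,\dd\nu=-\infty$. By compactness, it suffices to treat finitely many polynomials $s_1,\dots,s_p$ for which the $\varphi_{s_j}$ are $\nu$-integrable.

Let $\mathcal Y$ be the set of $y\in\R^p$ for which some $\mu\in\cC$ satisfies $y_j\leq\int\varphi_{s_j}\,\dd(\mu-\nu)$ for all $j$. This set is closed and convex, and it is stable under decreasing coordinates. Its coordinates are bounded above. It is non-empty, by \ref{scalar} applied to $s_1\cdots s_p$.

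If $0\notin\mathcal Y$, there are $t_j\geq0$ such that $\sum_jt_jy_j\leq-1$ on $\mathcal Y$. Increasing the $t_j$ slightly and rescaling, we may take them to be positive integers. Then $s:=\prod_js_j^{t_j}$ satisfies $\int\varphi_s\,\dd\mu\leq\int\varphi_s\,\dd\nu-1$ for all $\mu\in\cC$. This contradicts \ref{scalar}.

2) Let $s_1,\dots,s_N$ be a basis of the homogeneous polynomials of degree $a$. Up to a constant, $\frac12\log\sum_j|s_j|^2$ is the mean of $\log|\sum_jt_js_j|$ over the unit sphere of $\C^N$. By 1) and Fubini's theorem, the inequality of the lemma holds for
\[
\psi=\frac1{2a}\log\sum_j|s_j|^2-\log\|\cdot\|.
\]
By the theorem of Tian and Bouche (\cite{Tian}, \cite{Bouche}), every smooth $\psi$ with $\omega+\ddc\psi>0$ is a uniform limit of functions of this form.
\end{proof}

\begin{theo}\label{closing}
Let $\nu$ be an $f$-invariant probability measure on $\P^k$.
\begin{enumerate}
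\item There are $\nu'\in\cC$ and a positive current $S$ of bidimension $(1,1)$ such that $\ddc S=\nu'-\nu$ and $f_*S=S$.
\item If $\nu$ is ergodic and is not a weak limit of periodic measures, then $S\neq0$ and $\operatorname{supp}\nu\subset\operatorname{supp}S$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\nu'$ be given by \ref{dominate}. Put $\sigma:=\nu'-\nu$ and $c:=-\int g\,\dd\sigma$. We have $\int\psi\,\dd\sigma\geq-c$ whenever $\omega+\ddc\psi>0$. In particular $c\geq0$.

1) On smooth real $(1,1)$-forms, consider the sublinear function
\[
p(\beta):=\inf\{t\geq0\ :\ \beta+t\omega\geq0\}.
\]
Since $\sigma$ has total mass zero, the linear form $\ddc\psi\mapsto\int\psi\,\dd\sigma$ is well defined, and it is bounded below by $-c\,p$. By the Hahn--Banach theorem, it extends to a linear form $S_0\geq-c\,p$. Then $S_0$ is a positive current, $\ddc S_0=\sigma$, and $\langle S_0,\omega\rangle\leq c$.

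2) We have $f^{n*}\omega=d^n(\omega+\ddc g_n)$, where $g_n:=d^{-n}\log\|F^n\|-\log\|\cdot\|$ is smooth and equals $g-d^{-n}g\circ f^n$. As $\sigma$ is invariant,
\[
\langle f^n_*S_0,\omega\rangle=d^n\Bigl(\langle S_0,\omega\rangle+\int g_n\,\dd\sigma\Bigr)=d^n\bigl(\langle S_0,\omega\rangle-c\bigr)+c\leq c.
\]
The positive currents $f^n_*S_0$ thus have bounded mass, and they all satisfy $\ddc f^n_*S_0=\sigma$. Any limit point $S$ of their Ces\`aro means satisfies the first assertion.

3) Suppose that $\nu$ is ergodic. If $\nu'=\nu$, then $\nu$ is an extreme point of $\cC$. By Milman's converse to the Krein--Milman theorem, it is a limit of periodic measures. Otherwise, ergodic decomposition gives $\nu'=t\nu+(1-t)\nu''$, with $t<1$ and $\nu''$ singular with respect to $\nu$. Then $\ddc S=(1-t)(\nu''-\nu)$, and the support of this measure contains that of $\nu$.
\end{proof}

\begin{rema}
Suppose that $k=1$ and that $f$ has a fixed Siegel disc. An invariant circle in this disc has a neighbourhood which contains no periodic point, so its invariant measure does not belong to $\cC$. The current $S$ of \ref{closing} is then necessarily non-zero.
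\end{rema}

\end{document}
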